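# Brjuno Interpolation for the Semi-standard and Standard Maps

Claude

*Autonomous unpublished manuscript*

**Abstract**

The Brjuno function $B$ is expected to account for the singularities of critical functions in one-frequency small divisor problems, up to a continuous correction. For quadratic Siegel disks this is a theorem of Buff and Chéritat. For area-preserving maps the question goes back to numerical work of Marmi and of Marmi and Stark.

We prove the conjecture for the semi-standard map: if $K$ is its critical function, then $\log K+2B$ extends continuously to $\mathbb R$. We compute the extension at rational points and show that its Hölder exponent is at least $1/2$ almost everywhere.

We disprove the conjecture for the standard map. For the radius of convergence of the Lindstedt series, the correction is discontinuous on a dense set. For the breakdown threshold $\varepsilon_c$ of analytic invariant circles, $\log\varepsilon_c+\beta B$ is unbounded on every interval, whatever the exponent $\beta$. The proof produces, at arbitrarily small parameters, invariant circles of the standard map which are $C^\infty$ and not analytic.

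## 1. Introduction

### 1.1 The Brjuno function

For irrational $\omega$ let $x_0=\{\omega\}$, $x_{j+1}=\{1/x_j\}$, $\beta_{-1}=1$ and $\beta_j=x_0\cdots x_j$. Let $p_k/q_k$ be the convergents of $\omega$. The *Brjuno function* is
$$B(\omega)=\sum_{j\ge0}\beta_{j-1}\log x_j^{-1},$$
and $\omega$ is a *Brjuno number* when this sum is finite. We write $B_k(\omega)$ for the sum over $j<k$. At a rational point the algorithm stops, and $B_{finite}(p/q)$ is the sum of the finite terms, as in [MMY2].

Marmi, Moussa and Yoccoz studied $B$ and its complex extension [MMY1, MMY2] with an interpolation principle in view: the logarithm of a critical function should be a multiple of $-B$ plus a continuous, even $1/2$-Hölder, function. For quadratic Siegel disks, after Yoccoz's work [Yo], continuity was proved by Buff and Chéritat [BC], and the Hölder property on numbers of high type by Cheraghi and Chéritat [CC]. These proofs rely on the dynamics of one complex variable. Here we consider the two area-preserving maps for which the principle was also proposed.

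### 1.2 Three critical functions

We write the *standard map* as
$$(x,y)\mapsto(x+y+2\varepsilon\sin x,\ y+2\varepsilon\sin x).$$
If $h-\mathrm{id}$ is $2\pi$-periodic and
$$E_\omega(h):=h(\theta+2\pi\omega)-2h(\theta)+h(\theta-2\pi\omega)-2\varepsilon\sin h(\theta)=0,\tag{1.1}$$
then $\theta\mapsto(h(\theta),h(\theta)-h(\theta-2\pi\omega))$ is an invariant curve of rotation number $\omega$.

For irrational $\omega$, equation (1.1) has a unique odd formal solution $\theta+\sum_{n\ge1}\varepsilon^nv_n(\theta)$, the *Lindstedt series*. Each $v_n$ is a trigonometric polynomial of degree $n$. Its coefficient of $e^{in\theta}$ is $-i(-1)^nu_n$, where $u=\sum_{n\ge1}u_nz^n$ solves
$$D_nu_n=c_n,\qquad \sum_{n\ge1}c_nz^n=ze^{u(z)},\qquad D_n=4\sin^2\pi n\omega .\tag{1.2}$$
To see this, let $\varepsilon\to0$ with $z=-\varepsilon e^{i\theta}$ fixed. Equation (1.2) is the conjugacy equation of the *semi-standard map*, in which only the positive frequency of the sine is kept. Since $c_n$ involves only $D_1,\dots,D_{n-1}$, the number $c_q(p/q)>0$ is well defined.

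There are three critical functions.

- $K(\omega)$ is the radius of convergence of $u$.
- $\rho(\omega)=(\limsup_n\max_{\mathbb R}|v_n|^{1/n})^{-1}$ is the radius of convergence of the Lindstedt series. By Leja's polynomial lemma, it is also the infimum over real $\theta$ of the pointwise radii. Clearly $\rho\le K$.
- $\varepsilon_c(\omega)$ is the *breakdown threshold*: the supremum of the $\varepsilon$ such that, for every parameter in $[0,\varepsilon)$, there is an analytic homotopically non-trivial invariant circle of rotation number $\omega$. Our results remain true if one also requires an analytic conjugacy to the rotation.

Davie proved that $\log K+2B$ is bounded [Da]; see [CM] for more general potentials. Berretti and Gentile completed the proof that $\log\rho+2B$ is bounded [BG2].

The continuity of $\log K+2B$ was suggested by Marmi's computations ([Ma], see also [MM, Section 3]). Marmi and Stark proposed the interpolation for the standard map [MS]. As explained in [BG3], their statement concerns $\rho$, while their computations concern $\varepsilon_c$. Later computations [CL] pointed to the boundedness of $\log\varepsilon_c+B$. The question is also discussed in [Da] and [BG3], and the latter expresses doubts about interpolating $\varepsilon_c$ by $B$. We know of no earlier proof or disproof.

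### 1.3 Main results: one interpolation holds and two fail

Our first result (Theorem 2.6) is that *$\log K+2B$ extends to a continuous function $\Upsilon$ on $\mathbb R$*, with
$$\Upsilon(p/q)=2B_{finite}(p/q)-\frac1q\log\frac{q^3c_q(p/q)}{8\pi^2}.\tag{1.3}$$
At almost every point, $\Upsilon$ satisfies a Hölder condition of every exponent less than $1/2$.

For the standard map we prove the following.

(i) *The function $\log\rho+2B$ has upper envelope $\Upsilon$, and it is discontinuous at a dense set of Brjuno numbers* (Theorem 4.3).

(ii) *For a dense set of Brjuno numbers $\omega$, with $B(\omega)$ as large as one wishes, there is a $C^\infty$ non-analytic invariant circle of rotation number $\omega$ at some parameter $0<\varepsilon\le Ce^{-2B(\omega)}$* (Theorem 5.4).

(iii) *For every real $\beta$, the function $\log\varepsilon_c+\beta B$ is unbounded on every interval* (Corollary 5.5).

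Two questions are not settled here. We do not obtain a uniform Hölder estimate for $\Upsilon$, only an explicit weaker modulus of continuity. Also, (iii) concerns the first loss of analyticity: we do not say which invariant circles exist beyond it.

### 1.4 The method

For the semi-standard map, the main point is that the first $n$ coefficients nearly determine the growth rate of the later ones, until a much smaller divisor appears. This follows from a partial fraction identity.

For the standard map, a partial quotient $e^{bq}$ placed after the convergent $p/q$ adds $b$ to the Brjuno sum. It removes $2b$ from the width of analyticity, unless the coefficient of the resonance $p/q$ is abnormally small. The semi-standard theory excludes this at $\varepsilon=0$. A Harnack inequality carries the information to real $\varepsilon$, and infinitely many such steps exhaust the width.

Several ingredients are borrowed.

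- The use of positivity in (1.2) goes back at least to [Da], and (1.3) is modelled on the formula of [BC].
- The differential equations which appear near a rational number were found in [BM, BG1].
- Our Newton scheme is a variant of the one of Levi and Moser [LM].
- Smooth invariant curves were obtained by successive changes of the rotation number in [ABC], for Siegel disks.
- Potential theory in a parameter was applied to small divisors in [PM].

### 1.5 Summary of the contents

Section 2 treats the semi-standard map. Section 3 contains two perturbative tools for (1.1). In Section 4 we apply them near a fixed rational number and obtain (i). In Section 5 we prove (ii) and (iii). The Appendix collects the facts we use on continued fractions.

The letters $c,C$ denote positive constants, universal unless otherwise stated. We write $\|x\|_{\mathbb Z}$ for the distance from $x$ to $\mathbb Z$.

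## 2. The semi-standard map

In this section $\omega$ is irrational. We first compare the growth rates of $c_n$ at different scales, and then compute the effect of one very small divisor.

### 2.1 Trees and paths

**2.1.1** Expanding the exponential in (1.2) gives
$$c_n=\sum_T\ \prod_{v}\frac1{d_v!}\prod_{v\ne\mathrm{root}}\frac1{D_{|v|}} .\tag{2.1}$$
Here $T$ runs over the plane rooted trees with $n$ vertices, $d_v$ is the number of children of $v$, and $|v|$ is the size of the subtree rooted at $v$. Without the divisors, the sum equals $n^{n-1}/n!\in[1,e^n]$.

Put $\ell_0=1$ and $\ell_k=ku_k$. Differentiating $ze^u$ gives
$$D_n\ell_n=nc_n=\sum_{k=0}^{n-1}\ell_kc_{n-k},\tag{2.2}$$
and therefore
$$\ell_n=\sum_{0=k_0<\dots<k_r=n}\ \prod_{i=1}^r\frac{c_{k_i-k_{i-1}}}{D_{k_i}}.\tag{2.3}$$

**Lemma 2.1** *The sequence $c_n/8$ is supermultiplicative.*

*Proof.* If $k\ge j$, then (2.2) gives $(j+k)c_{j+k}\ge \ell_kc_j\ge kc_kc_j/4$. $\square$

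**2.1.2** For $1\le j\le n$ define
$$\Gamma(j,n)=\sum_{j=k_0<\dots<k_r=n}\ \prod_{i=1}^rc_{k_i-k_{i-1}}\prod_{i=0}^r\frac1{D_{k_i}} .$$

**Lemma 2.2** *One has* $\displaystyle \Gamma(j,n)\le n\sum_{k=j}^n\frac{\ell_{k-j}\,\ell_{n-k}}{D_k}$.

*Proof.* Let $\zeta_l=e^{2\pi ik_l\omega}$. By partial fractions,
$$\prod_{l=0}^r\frac1{1-\zeta_l}=\sum_{m=0}^r\frac1{1-\zeta_m}\prod_{l\ne m}\frac1{\zeta_m-\zeta_l}.$$
Since $r+1\le n$, the Cauchy–Schwarz inequality gives
$$\prod_l\frac1{D_{k_l}}\le n\sum_m\frac1{D_{k_m}}\prod_{l\ne m}\frac1{D_{|k_l-k_m|}}.$$
Multiply by the factors $c$ and sum over the paths with a marked point $k_m=k$. By (2.3), the part after $k$ contributes $\ell_{n-k}$. The part before $k$, read backwards, contributes $\ell_{k-j}$. $\square$

### 2.2 Growth rates at finite order

Set
$$M_n=\max_{1\le k\le n}\frac1k\log\frac{c_k}8,\qquad L_n=\max_{0<k<n}\log\frac1{\|k\omega\|_{\mathbb Z}},\qquad L_1=\log2 .$$
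Dirichlet's theorem gives $L_n\ge\log n$, and (A1.1) gives $L_{q_k}\le\log 2q_k$. For $k<n$ one has $e^{-2L_n}\le D_k\le4$. Hence, by (2.1), $|M_m|\le CL_n$ for $m\le n$.

By Lemma 2.1, $M_n$ increases to $\lim\frac1n\log c_n$. For a Brjuno number $\log D_n=o(n)$, so this limit is $-\log K(\omega)$.

**Proposition 2.3** *For $1\le m\le n$,*
$$0\le M_n-M_m\le CL_n/m,\tag{2.4}$$
$$|\log c_n-nM_n|\le CL_n\log 2n.\tag{2.5}$$

*Proof.* Let $n\ge2$. Write $u=u^-+u^+$, where $u^-$ contains the degrees $\le n/2$, and put $\sum e_jz^j=ze^{u^-}$. Modulo $z^{n+1}$ we have $(u^+)^2=0$, so $ze^u=ze^{u^-}+ze^uu^+$. Thus, for $n/2<k\le n$,
$$D_ku_k=e_k+\sum_{n/2<j<k}c_{k-j}u_j.$$
Solving this triangular system gives
$$c_n=D_n\sum_{n/2<j\le n}e_j\,\Gamma(j,n).\tag{2.6}$$

The number $e_j$ is the sum of the terms $u_{k_1}\cdots u_{k_d}/d!$ with all $k_i\le n/2$ and $\sum k_i=j-1$. Single out the first factor at which the partial sum of the $k_i$ reaches $(j-1)/2$. If $d'$ factors precede it and $d''$ follow it, then $d!\ge d'!\,d''!$. Hence
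$$e_j\le\sum c_{l+1}\,u_k\,c_{l'+1},$$
where $l+k+l'=j-1$, $k\le n/2$ and $l,l'\le(n-1)/2$.

Insert this and Lemma 2.2 in (2.6). Every coefficient $c$, $u$ or $\ell$ on the right now has index at most $\lceil n/2\rceil\le 2n/3$. In each product the indices add up to $n+1$. The number of terms, the divisors in $u$ and $\ell$, and the ratios $D_n/D_k$ cost a factor $e^{CL_n}$. Therefore
$$\frac1n\log\frac{c_n}8\le M_{\lceil n/2\rceil}+CL_n/n .$$
Apply this at an index realizing $M_n$, and repeat until the index is at most $m$. The errors are bounded by a geometric series, which proves (2.4).

For (2.5), let $\Lambda_n=nM_n-\log(c_n/8)\ge0$. Take an index realizing $M_n$, and let $n-r$ be its largest multiple not exceeding $n$. Then $r<n/2$. By Lemma 2.1, $\Lambda_n=0$ if $r=0$, and otherwise
$$\Lambda_n\le r(M_n-M_r)+\Lambda_r\le CL_n+\Lambda_r.$$
Iterating gives (2.5). $\square$

### 2.3 Behaviour near a rational number

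Fix $k$ and write $p/q=p_k/q_k$, $Q=q_{k+1}$ and $\tau=\omega-p/q$. Then $1/(2qQ)<|\tau|<1/(qQ)$.

**Lemma 2.4** *One has $|\log c_q(\omega)-\log c_q(p/q)|\le C\log^22q$.*

*Proof.* For $0<j<q$ we have $|j\tau|<1/q$ and $\|j\omega\|_{\mathbb Z}>1/(2q)$, so $\|jp/q\|_{\mathbb Z}\le3\|j\omega\|_{\mathbb Z}$. Hence
$$\Big|\log\frac{D_j(\omega)}{D_j(p/q)}\Big|\le\frac{Cj}{q^2\|jp/q\|_{\mathbb Z}}.$$
In a tree with $q$ vertices, the non-root vertices with $s\le|v|<2s$ form at most $q/s$ chains. Along a chain the sizes are distinct, so the sum of $\||v|p/q\|_{\mathbb Z}^{-1}$ is at most $Cq\log2q$. Each dyadic range of sizes therefore changes the logarithm of a term of (2.1) by at most $C\log 2q$. $\square$

Together with (2.5), this shows that for every Brjuno number
$$\lim_{k\to\infty}\frac1{q_k}\log c_{q_k}(p_k/q_k)=-\log K(\omega).\tag{2.7}$$

**Proposition 2.5** *There are $A_0>0$ and $0<a<1/8$ such that, if $\log Q\ge A_0\log^22q$, then*
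$$\Big|M_Q-\frac1q\log\frac{c_q(p/q)}{8\pi^2q\tau^2}\Big|\le \frac{C}{qQ^{a}} .$$

*Proof.* We eliminate the non-resonant terms, and compare the resulting equation with one that can be solved explicitly.

(a) Define $W(Z)=\sum_{q\nmid l}W_lZ^l$ and $\mu_j$ by
$$Ze^{W(Z)}=\sum_{q\nmid l}D_l(p/q)W_lZ^l+\sum_{j\ge1}\mu_jZ^{jq}.$$
Then $\mu_j$ is the sum (2.1) at $p/q$, taken over the trees with $jq$ vertices in which no proper subtree has size divisible by $q$. In particular $\mu_1=c_q(p/q)$. We claim that
$$\log\mu_j\le j\log\mu_1+Cj(\log j+\log^22q).\tag{2.8}$$

Let $j\ge2$ and $n=jq$. Choose an irrational $\omega'$ with $1/(4n^3)\le\omega'-p/q\le1/(2n^3)$. For $l<n$ not divisible by $q$, one has $D_l(\omega')=D_l(p/q)e^{O(1/n)}$. Thus $\mu_j\le Cc_n(\omega')$ and $c_q(\omega')\le C\mu_1$. Also $L_n(\omega')\le C\log n$ and $L_q(\omega')\le\log 2q$. Proposition 2.3 now gives
$$\log c_n(\omega')\le nM_q(\omega')+Cj\log n\le j\log c_q(\omega')+Cj(\log n+\log^22q),$$
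which proves (2.8).

(b) Let now $m=\lceil Q^{2a}\rceil$ and $n=mq$. For $a$ small and $A_0$ large, $mq^2\le Q^{1/2}$. Replace $D_l$ in (1.2) by
$$D_l^*=D_l(p/q)\quad(q\nmid l),\qquad D_l^*=(2\pi l\tau)^2\quad(q\mid l),$$
and mark the new solution with a star. For $l\le n$ one has $D_l/D_l^*=e^{O(mq/Q)}$, so
$$\tfrac1n\log c_n=\tfrac1n\log c_n^*+O(mq/Q).\tag{2.9}$$

Multiplication by a series in $z^q$ preserves exponents modulo $q$. Hence $u^*=f+W(ze^f)$, where $f$ is the series in $z^q$ which vanishes at $0$ and solves
$$(2\pi\tau)^2(z\partial_z)^2f=\sum_j\mu_j(ze^f)^{jq}.$$
Put $\Theta=\mu_1/(8\pi^2q\tau^2)$, $t=\Theta z^q$ and $F(t)=qf(z)=\sum F_jt^j$. The equation becomes
$$(t\partial_t)^2F=2\sum_{j\ge1}\nu_j(te^F)^j,\qquad \nu_j=\mu_j\mu_1^{-j}(8\pi^2q\tau^2)^{j-1}.\tag{2.10}$$
Here $\nu_1=1$. By (2.8), $\nu_j\le\kappa^{j-1}$ for $j\le m$, with $\kappa=m^Ce^{C\log^22q}Q^{-2}$. For $a$ small and $A_0$ large, $\kappa\le1/(2m^3)$.

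(c) The series $\bar F=-2\log(1-\lambda t)$ satisfies $(t\partial_t)^2\bar F=2\lambda y$, where $y=te^{\bar F}$. For $\lambda=1$ it is a coefficientwise subsolution of (2.10).

Take next $\lambda=1+1/m$. The coefficients of $t^j$ in $y$ and $y^2$ are $j\lambda^{j-1}$ and $(j^3-j)\lambda^{j-2}/6$. So, coefficientwise up to order $m$, we have $y^2\le m^2y$ and
$$\sum\nu_jy^j\le y/(1-\kappa m^2)\le\lambda y.$$
Thus $\bar F$ is a supersolution up to order $m$. By induction on the order, $2/m\le F_m\le2e/m$.

Since $c_n^*=(2\pi n\tau)^2F_m\Theta^m/q$, we get $\log c_n^*=m\log\Theta+O(\log Q)$. By Proposition 2.3 and (2.9),
$$M_Q=\frac1q\log\Theta+O\Big(\frac{\log^2Q}{mq}+\frac{mq}Q\Big).\qquad\square$$

### 2.4 Continuity of the correction

**Theorem 2.6** *The function $\log K+2B$ is the restriction to the Brjuno numbers of a continuous function $\Upsilon$ on $\mathbb R$, given on $\mathbb Q$ by (1.3). Moreover:*

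1. *For every irrational $\omega$ and every $k$, $|\Upsilon(\omega)-\Upsilon(p_k/q_k)|\le Cq_k^{-1}\log^22q_k$.*
2. *If $|\omega-\omega'|=t<1$, then $|\Upsilon(\omega)-\Upsilon(\omega')|\le C\exp(-c\sqrt{\log(1/t)})$.*
3. *If $\log q_{k+1}/\log q_k\to1$, which holds for almost every $\omega$, then $|\Upsilon(\omega')-\Upsilon(\omega)|\le|\omega'-\omega|^{1/2-o(1)}$ as $\omega'\to\omega$.*

*Proof.* Define $\Upsilon$ on $\mathbb Q$ by (1.3). For irrational $\omega$ put $\Upsilon_k=2B_k(\omega)-M_{q_k}$. With the notation of Section 2.3, Lemma A1.1, (2.5) and Lemma 2.4 give
$$|\Upsilon_k-\Upsilon(p/q)|\le Cq^{-1}\log^22q.\tag{2.11}$$
If $\log Q\ge A_0\log^22q$, then Lemma A1.1 and Proposition 2.5 give
$$|\Upsilon_{k+1}-\Upsilon(p/q)|\le Cq^{-1}Q^{-a}.\tag{2.12}$$
Otherwise we use that $B_{k+1}-B_k$ and $M_Q-M_q$ are both $O(q^{-1}\log2Q)$. In either case
$$|\Upsilon_{k+1}-\Upsilon_k|\le Cq_k^{-1}\log^22q_k .$$
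As $q_{k+2}\ge2q_k$, the sequence $\Upsilon_k$ has a limit $\Upsilon(\omega)$, and assertion 1 holds. For a Brjuno number this limit is $\log K+2B$.

Next,
$$|\Upsilon(\omega)-\Upsilon(p/q)|\le C\exp(-c\sqrt{\log Q}).\tag{2.13}$$
This follows from (2.12) when $\log Q\ge A_0\log^22q$, and from assertion 1 otherwise. In particular, $\Upsilon(p/q)$ is the limit of $\Upsilon$ along irrational numbers tending to $p/q$. By Lemma A1.2, (2.13) gives assertion 2 for irrational pairs, and hence for all pairs.

For assertion 3, we may take $\omega'$ irrational. Let $t=|\omega-\omega'|$, and let $k$ be the largest index with $2q_kq_{k+1}t<1$. Then $q_{k-1}=t^{-1/2+o(1)}$, and $p_{k-1}/q_{k-1}$ is a convergent of $\omega'$ by Lemma A1.2. Apply assertion 1 to both numbers. $\square$

## 3. Approximate invariant circles

We now turn to (1.1). We need a KAM theorem which tolerates an error of the order of the square of the diophantine constant. We also need a way of isolating a single resonance.

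### 3.1 Notations and identities

**3.1.1** Let $S_s=\{|\operatorname{Im}\theta|<s\}$. For a $2\pi$-periodic function $f$ put
$$|f|_s=\sup_{S_s}|f|,\qquad \|f\|_s=\sum_k|\hat f(k)|e^{s|k|}.$$
The second norm is submultiplicative. One has $|f|_s\le\|f\|_s$, and $\|f\|_{s-\delta}\le C\delta^{-1}|f|_s$ for $0<\delta<\min(1,s)$.

A *lift* is an odd holomorphic function $h$ on a strip such that $h-\mathrm{id}$ is $2\pi$-periodic. With $\alpha=2\pi\omega$, we set
$$\nabla f=f-f(\cdot-\alpha),\qquad\nabla_+f=f(\cdot+\alpha)-f,\qquad A=h'\,h'(\cdot+\alpha),\qquad\Phi(h)=h'E_\omega(h).$$
The function $\Phi(h)$ is odd, so it has mean zero.

Suppose that
$$\|k\omega\|_{\mathbb Z}\ge\gamma/k\quad\text{for all }k\ge1.\tag{3.1}$$
Then $\nabla$ and $\nabla_+$ can be inverted on functions of mean zero. In either norm, this costs a factor $C\gamma^{-1}\delta^{-2}$ for a loss $\delta$ of width.

**3.1.2** A direct computation gives
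$$h'\,DE_\omega(h)[h'w]=\nabla(A\nabla_+w)+h'E_\omega(h)'\,w.\tag{3.2}$$

Let $g$ be another lift and $d=\nabla_+g-\alpha$. Assume that $g'$ and $h'$ are bounded. Taylor's formula gives
$$\Phi(h\circ g)=g'\big[\Phi(h)(g)+A(g)\,d-A(g-\alpha)\,d(\cdot-\alpha)\big]+O(|h''||d|^2).\tag{3.3}$$
For every periodic $f$ we also have
$$g'f(g-\alpha)=\big(g'f(g)\big)(\cdot-\alpha)+O(|f||d'|+|f'||d|).\tag{3.4}$$
The remainders involve suprema over the strips concerned.

### 3.2 A KAM theorem

**Proposition 3.1** *For $M\ge1$ there are $c_M,C_M>0$ with the following property. Assume (3.1), and let $h$ be a lift on $S_s$ with $M^{-1}\le|h'|\le M$ and $|\arg h'|\le\pi/8$. Let $0<\delta<\min(1,s)$. Assume that $\Phi(h)=\nabla\chi+\zeta$, with $\chi,\zeta$ periodic and*
$$\kappa:=\gamma^{-1}|\chi|_s+\gamma^{-2}|\zeta|_s\le c_M\delta^5 .$$
*Then there is a lift $g$ such that $E_\omega(h\circ g)=0$ and, on $S_{s-\delta}$,*
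$$|g'-1|+|(h\circ g)'-h'|\le C_M\kappa\delta^{-5},\qquad|\nabla_+g-\alpha|\le C_M\gamma\kappa\delta^{-2}.$$
*The lift $g$ does not depend on $s,\delta,\chi,\zeta$. It is real for real data. It is holomorphic in $\varepsilon$ when $h$ is and the hypotheses hold locally uniformly.*

*Proof.* Constants depend on $M$. Since $|\arg A|\le\pi/4$, the mean of $1/A$ is bounded away from zero. So there are unique functions $d,w$ of mean zero with
$$\nabla(Ad)=-\Phi(h),\qquad\nabla_+w=d .$$
By uniqueness, $w$ is odd. Losing a fixed fraction of $\delta$ in width at each estimate, we have
$$|d|\le C\gamma\kappa\delta^{-2},\qquad|w|+\delta|w'|\le C\gamma^{-1}\delta^{-2}|d|.$$

Let $g_0=\mathrm{id}+w$. Substituting $\Phi(h)=-\nabla(Ad)$ in (3.3) and using (3.4), we get
$$\Phi(h\circ g_0)=\nabla\big[g_0'A(g_0)(d-d\circ g_0)\big]+O(\delta^{-1}|d|^2).$$
The bracket is $O(|d'||w|)=O(\gamma^{-1}\delta^{-3}|d|^2)$. Hence the function $d_1$ associated with $h\circ g_0$ satisfies $|d_1|\le C\gamma^{-1}\delta^{-3}|d|^2$.

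Iterate, with a loss of width $\delta_j=2^{-j-1}\delta$ at step $j$. The numbers $\kappa_j=|d_j|/\gamma$ satisfy $\kappa_0\le C\kappa\delta^{-2}$ and $\kappa_{j+1}\le C\delta_j^{-3}\kappa_j^2$. For $c_M$ small, it follows that $\delta_j^{-3}\kappa_j\le C2^{-j}\kappa\delta^{-5}$.

At step $j$, both $g_j'-1$ and the change in $h'$ are $O(\delta_j^{-3}\kappa_j)$. So the bounds $(2M)^{-1}\le|h'|\le2M$ and $|\arg h'|\le\pi/6$ persist, and they suffice for the next step. The composition $g=g_0\circ g_1\circ\cdots$ converges, and $|\nabla_+g-\alpha|\le C\sum|d_j|$. The last assertions hold for every iterate, hence for the limit. $\square$

### 3.3 Isolating one resonance

**Lemma 3.2** *Let $p/q$ be reduced, with $q$ larger than a universal constant. Let $|\varepsilon|e^s\le1$, and let $h$ be a lift with*
$$\|h'-1\|_s\le1/10,\qquad\|h''\|_s\le q,\qquad\|E_{p/q}(h)'\|_s\le q^{-5}.$$
*For real $\nu$ with $|\nu-p/q|\le q^{-6}$, there is a lift $H_\nu$ with $\|H_\nu'-h'\|_s\le Cq^{-2}$ and*
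$$h'E_\nu(H_\nu)=R_\nu\sin q\theta+T_\nu ,$$
*where $T_\nu$ contains only frequencies $|k|\ge2q$. Moreover*
$$|R_\nu|e^{qs}+\|T_\nu\|_s\le1,\qquad|R_\nu-R_{p/q}|\le Cq^2|\nu-p/q|e^{-qs}.$$
*The construction does not depend on $s$, and it preserves reality and holomorphic dependence on $\varepsilon$.*

*Proof.* Let $\Pi$ be the projection on the frequencies $0<|k|<2q$, $|k|\ne q$. We seek $H_\nu=h+h'w$, with $w$ odd and in the range of $\Pi$. By (3.2), with $\alpha=2\pi\nu$,
$$G(\nu,w):=h'E_\nu(h+h'w)=h'E_\nu(h)+\nabla(A\nabla_+w)+h'E_\nu(h)'w+\mathcal N(w).$$
Here $E_\nu(h)$ and $E_\nu(h)'$ have norm $O(q^{-5})$. Since $\|\varepsilon e^{\pm ih}\|_s\le C$, the nonlinear term $\mathcal N$ has Lipschitz constant $Cr$ on the ball of radius $r\le1$.

On the range of $\Pi$ one has $\|k\nu\|_{\mathbb Z}\ge1/(2q)$. Also $\|A-1\|_s<1/4$. Hence $\Pi\nabla A\nabla_+=\nabla(\Pi A)\nabla_+$ is invertible there, with inverse of norm at most $Cq^2$, and it preserves parity. The equation $\Pi G=0$ is therefore solved by a contraction on a ball of radius $Cq^{-3}$. At the solution, $G$ is odd and $\|G\|_s\le Cq^{-3}\le1$.

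On this ball, $G$ is $C$-Lipschitz in $(\nu,w)$, and $\|\Pi G(\nu,w)-\Pi G(\nu,\tilde w)\|_s\ge cq^{-2}\|w-\tilde w\|_s$. So the solution $w$ and the corresponding $G$ are $Cq^2$-Lipschitz in $\nu$. $\square$

## 4. The standard map near a rational number

In this section the rational number is fixed and the next partial quotient tends to infinity. We obtain a nearly optimal disk of convergence, and a continuation far beyond it along the real axis.

### 4.1 The disk of convergence

**4.1.1** Let $p/q=[a_0,\dots,a_k]$ with $q\ge2$. For $N\ge q$ put
$$\omega_N=[a_0,\dots,a_k,N,1,1,\dots].$$
This number satisfies (3.1) with $\gamma=1/(N+2)$. The difference $\tau=\omega_N-p/q$ satisfies $\gamma\le q^2|\tau|\le1/N$. By Lemma A1.1, uniformly in $p/q$,
$$B(\omega_N)=B_{finite}(p/q)+\frac{\log N}q+O\Big(\frac{\log N}{Nq}\Big).\tag{4.1}$$
Theorem 2.6 then gives, as $N\to\infty$,
$$K(\omega_N)^q\sim\frac{8\pi^2}{q^3c_q(p/q)N^2}.\tag{4.2}$$

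**4.1.2** Let $P$ be the Lindstedt series of $\omega_N$ truncated at order $q$, with the frequencies $\pm q$ removed from $v_q$. Then $P-\mathrm{id}$ is a polynomial in $\varepsilon e^{\pm i\theta}$ whose coefficients stay bounded as $N\to\infty$. For $|\varepsilon|e^s\le1$ we have on $S_s$
$$\Phi(P)=2c_q(\omega_N)(-\varepsilon)^q\sin q\theta+O\big((|\varepsilon|e^s)^{q+1}\big),\tag{4.3}$$
with a constant depending only on $p/q$.

**Proposition 4.1** *If $q$ is large, and $N$ is large depending on $q$, there is $r<1$ with*
$$0\le\log\big(K(\omega_N)/r\big)\le C\frac{\log q}q$$
*such that the Lindstedt series of $\omega_N$ converges for $|\varepsilon|e^{|\operatorname{Im}\theta|}<r$. Its sum satisfies $\|h_\varepsilon'-1\|_{\log(r/|\varepsilon|)}\le1/500$.*

*Proof.* Define $r_1$ by $c_q(p/q)r_1^q=q^{-10}N^{-2}$, and put $r=r_1e^{-2/q}$. Let $|\varepsilon|<r$ and $s=\log(r_1/|\varepsilon|)$. As $N\to\infty$, we have $\|P'-1\|_s\to0$, and (4.3) gives $\gamma^{-2}|\Phi(P)|_s\le4q^{-10}$.

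Proposition 3.1, with $\delta=1/q$, yields a solution holomorphic in $\varepsilon$ with $\|h_\varepsilon'-P'\|_{s-2/q}\le Cq^{-4}$. Its Taylor series is the Lindstedt series, so $r\le\rho\le K$. The upper bound on $K/r$ follows from (4.2). $\square$

### 4.2 Continuation along the real axis

**Proposition 4.2** *Fix $p/q$ with $q\ge2$, and $T>1$. For large $N$, the sum of the Lindstedt series of $\omega_N$ extends holomorphically to a neighborhood of $[0,TK(\omega_N)]\times\mathbb R$. For $\varepsilon$ in this segment it is a diffeomorphism of $\mathbb R$. In particular $\varepsilon_c(\omega_N)/K(\omega_N)\to\infty$.*

*Proof.* Constants depend on $p/q$ and $T$. For real $t$, the pendulum equation $g''=t\sin qg$ has a unique solution with
$$g(0)=0,\qquad g'>0,\qquad g(\theta+2\pi/q)=g(\theta)+2\pi/q.$$
Indeed, the period of the rotating solutions decreases from $\infty$ to $0$, with non-zero derivative, as the energy increases. This solution is odd and analytic in $(t,\theta)$.

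Take $t=-2c_q(\omega_N)(-\varepsilon)^q/(2\pi\tau)^2$. Let $\varepsilon$ lie within distance $\eta K(\omega_N)$ of $[0,TK(\omega_N)]$, with $\eta$ small and fixed. By (4.2), $t$ stays close to a compact real interval. So $g$ is a lift on a fixed strip, where $|g'|$ is bounded above and below and $|\arg g'|\le\pi/10$.

As $g-\mathrm{id}$ has period $2\pi/q$, the function $d=\nabla_+g-\alpha$ satisfies
$$d,\ d'=O(\gamma),\qquad\nabla d=(2\pi\tau)^2g''+O(\gamma^4).$$
For $h=P$, the functions $h''$, $A-1$ and $A'$ are $O(\varepsilon)$. By (3.3) and (3.4),
$$\Phi(P\circ g)=g'\big[\Phi(P)(g)+\nabla d\big]+\nabla\big[g'(A(g)-1)d\big]+O(\varepsilon\gamma^2).$$
By (4.3) and the choice of $t$, the first bracket is $O(|\varepsilon|\gamma^2+\gamma^4)$. The second is $O(\varepsilon\gamma)$. So $\kappa\to0$ as $N\to\infty$, and Proposition 3.1 applies to $P\circ g$. $\square$

### 4.3 Discontinuity of the correction

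**Theorem 4.3**

1. *For every $x\in\mathbb R$, the upper limit of $\log\rho(\omega)+2B(\omega)$, as $\omega\to x$ through Brjuno numbers, is $\Upsilon(x)$.*
2. *For every $p/q$ with $q\ge2$ and all large $N$, $\rho(\omega_N)<K(\omega_N)$.*

*Consequently $\log\rho+2B$ is discontinuous at these points $\omega_N$, which form a dense set.*

*Proof.* The upper bound in assertion 1 follows from $\rho\le K$ and Theorem 2.6. For the lower bound, apply Proposition 4.1 with $p/q\to x$ and $q\to\infty$.

For assertion 2, apply Proposition 4.2 with $T=2$. The solution is holomorphic in $\varepsilon$ on the union $U$ of the disk $\{|\varepsilon|<\rho\}$ and a convex neighborhood of $[0,2K]$. This domain is star-shaped and strictly contains the disk. So it contains a simply connected $U'\Subset U$ whose conformal radius $r'$ at $0$ exceeds $\rho$.

The $n$-th Fourier coefficient of $h_\varepsilon-\mathrm{id}$ is bounded on $U'$, uniformly in $n$. Its Taylor series begins with $\pm iu_n\varepsilon^n$. Composing with the Riemann map of $U'$ and using Cauchy's estimate gives $u_n=O(r'^{-n})$. Hence $K\ge r'>\rho$. $\square$

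## 5. Smooth circles and the breakdown threshold

We now insert infinitely many large partial quotients. After each insertion we keep track of a width of analyticity $\sigma(\varepsilon)$ for complex values of the parameter.

### 5.1 Stages

**Definition 5.1** Let $0<b\le1/2$. A *stage of size $b$* consists of a number $\omega$ with bounded partial quotients, a bounded simply connected domain $\Omega\ni0$, functions $\sigma,\psi$ on $\overline\Omega$, and lifts $(h_\varepsilon)_{\varepsilon\in\Omega}$, with the following properties.

(S1) The function $\sigma+\log|\varepsilon|$ is finite, continuous and $\le0$ on $\overline\Omega$, and superharmonic in $\Omega$. One has $\sigma>0$ in $\Omega$ and $\sigma=0$ on $\partial\Omega$. The function $\sigma$ is harmonic where $0<\sigma<2b$.

(S2) The function $\psi$ is continuous, $\psi\le1$ and $\psi(0)\ge1/2+b$. Both $\psi$ and $\sigma+\log|\varepsilon|$ are harmonic in $\Omega\cap\{\psi>0\}$.

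(S3) The function $h_\varepsilon(\theta)$ is holomorphic on $\{(\varepsilon,\theta):|\operatorname{Im}\theta|<\sigma(\varepsilon)\}$, is real for real arguments, and solves (1.1). Moreover $\sup_{\varepsilon\neq0}\|h_\varepsilon'-1\|_{\sigma(\varepsilon)}<1/400$.

The *flux* of the stage is $\int_{\sigma=t}|\operatorname{grad}\sigma|$, which is the same for all regular values $t\in(0,2b)$. Its *defect* is
$$\log K(\omega)-(\sigma+\log|\varepsilon|)(0).$$

Proposition 4.1 provides stages of any size, with flux $2\pi$ and arbitrarily small defect. One takes $\Omega=\{|\varepsilon|<r\}$, $\sigma=\log(r/|\varepsilon|)$ and $\psi=1$.

### 5.2 A Harnack inequality

Consider a stage of size $b$ and flux at most $m$. Let $\Omega^*$ be the component of $\{\sigma>b\}$ containing $0$.

**Lemma 5.2** *Let $R$ be holomorphic in $\Omega^*$, with a zero of order exactly $q$ at $0$. Assume that*
$$X=-\tfrac1q\log|R|-\sigma+\mathrm{const}$$
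*is non-negative and that $X(0)\le\eta$, where $\eta>0$. Then, for some $t\in(5b/4,7b/4)$, the component $W$ of $\{\sigma>t\}$ containing $0$ is a Jordan domain and $X\le C(b,m)\eta$ on $\partial W$.*

*Proof.* On $\Omega^*\cap\{\sigma<2b\}$, the function $X+\eta$ is positive and superharmonic. Put $Y=\log(X+\eta)$. Testing against $\phi^2/(X+\eta)$ gives the classical inequality
$$\int\phi^2|\operatorname{grad}Y|^2\le4\int|\operatorname{grad}\phi|^2$$
for Lipschitz $\phi$ compactly supported in that set.

Take for $\phi$ the piecewise linear function of $\sigma$ which equals $1$ on $[5b/4,7b/4]$ and vanishes outside $[9b/8,15b/8]$. By the coarea formula, the right-hand side is at most $Cm/b$. Applying the same formula on the left, we find a regular value $t\in(5b/4,7b/4)$ whose level set in $\Omega^*$ avoids the zeros of $R$ and satisfies
$$\int_{\sigma=t}\frac{|\operatorname{grad}Y|^2}{|\operatorname{grad}\sigma|}\le \frac{Cm}{b^2}.$$
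By the Cauchy–Schwarz inequality, $\int_{\sigma=t}|\operatorname{grad}Y|\le Cm/b$.

The domain $W$ has smooth boundary. It has no holes, by the minimum principle for $\sigma$. So $\partial W$ is a single curve, on which $Y$ oscillates by at most $Cm/b$.

It remains to bound $\mu=\min_{\partial W}X$. By (S2), the function $X-\mu\psi$ is superharmonic in $W\cap\{\psi>0\}$. It is non-negative on the boundary of that set. Hence $\mu\le X(0)/\psi(0)\le2\eta$. $\square$

### 5.3 The inductive step

For real $\varepsilon\in\Omega$, let $\varphi_\varepsilon(x)=h_\varepsilon(h_\varepsilon^{-1}(x)+2\pi\omega)$ be the map induced on the invariant circle.

**Proposition 5.3** *For all $b,m$ there is $\eta_0(b,m)>0$ with the following property. Given a stage of size $b$, flux $\le m$ and defect $<\eta_0$, there is $\tilde m$ such that, for every $\eta>0$, there is a stage of size $b/20$, flux $\le\tilde m$ and defect $<\eta$, marked with tildes, which satisfies:*

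1. *The closure of $\tilde\Omega$ lies in $\{\sigma>b\}$, and $\sigma-3b\le\tilde\sigma\le\sigma$ on it.*
2. *$|\tilde\omega-\omega|<\eta$, $\ B(\tilde\omega)\le B(\omega)+2b$, and $\|\tilde h_\varepsilon'-h_\varepsilon'\|_{\tilde\sigma(\varepsilon)}<\eta$.*
3. *There is $\iota>0$ such that $\sup_{\mathbb R}|\varphi-\tilde\varphi_\varepsilon|>\iota$ whenever $\varepsilon\in\tilde\Omega$ is real, $\tilde\sigma(\varepsilon)<b/6$, and $\varphi$ is real on $\mathbb R$ and holomorphic in $S_{2b}$, with $\varphi-\mathrm{id}$ periodic and $|\varphi'-1|_{2b}\le1/100$.*

*Proof.* Choose $\eta_0\le b^2/4$ with $2\eta_0C(b,m)\le b/8$, and put $\delta=\min(b/200,\eta_0/2,\eta/4)$. Let $p/q$ be a convergent of $\omega$, and let $\tilde\omega=\omega_N$ as in 4.1.1, with $N=\lceil e^{bq}\rceil$.

We let $q\to\infty$. The estimates below are uniform in $\varepsilon$, and their constants may depend on $\delta$ and on the given stage. We have $|\tilde\omega-p/q|\le q^{-2}e^{-bq}$, and $\tilde\omega$ satisfies (3.1) with $\gamma\sim e^{-bq}$. By (4.1) and Theorem 2.6,
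$$B(\tilde\omega)\to B(\omega)+b,\qquad\log K(\tilde\omega)\to\log K(\omega)-2b.\tag{5.1}$$

**5.3.1** *The resonant coefficient.* Let $\varepsilon\in\Omega^*$ and $s=\sigma(\varepsilon)-\delta$. By (3.2), the operator $\mathcal L=DE_\omega(h_\varepsilon)$ can be inverted on odd functions, with an arbitrarily small loss of width. Put
$$h^{(0)}=h_\varepsilon,\qquad h^{(j+1)}=h^{(j)}-\mathcal L^{-1}E_{p/q}(h^{(j)}).$$
The initial error is $O(q^{-2})$, and $DE_{p/q}(h^{(j)})-\mathcal L=O(q^{-2})$. So each step gains a factor $O(q^{-2})$, and $\bar h=h^{(2)}$ satisfies
$$\|E_{p/q}(\bar h)'\|_s=O(q^{-6}),\qquad\|\bar h'-h_\varepsilon'\|_s=O(q^{-2}),\qquad\|\bar h''\|_s=O(1).$$

Apply Lemma 3.2 to $\bar h$, and write $R(\varepsilon)=R_{p/q}$. This function is holomorphic in $\Omega^*$, the singularity at $0$ being removable, and $|R|\le e^{-qs}$. We claim that
$$R(\varepsilon)=2c_q(p/q)(-\varepsilon)^q+O(\varepsilon^{q+1})\quad\text{as }\varepsilon\to0.\tag{5.2}$$

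Indeed, $s=-\log|\varepsilon|+O(1)$. So the $k$-th Fourier coefficients of $H_{p/q}-\mathrm{id}$, $\bar h'$ and $T_{p/q}$ are $O(\varepsilon^{|k|})$. Let $\varepsilon\to0$ with $z=-\varepsilon e^{i\theta}$ small and fixed. Then $i(H_{p/q}-\theta)$ tends to a series $U=\sum_{k\ge1}U_kz^k$, and
$$(1+O(z))\Big(ze^{U}-\sum_kD_k(p/q)U_kz^k\Big)=\frac{z^q}2\lim_{\varepsilon\to0}\frac{R(\varepsilon)}{(-\varepsilon)^q}+O(z^{2q}).$$
Thus $U$ solves (1.2) below order $q$. As $D_q(p/q)=0$, the terms of order $q$ give (5.2).

**5.3.2** *The new domain.* Put
$$X=-\tfrac1q\log|R|-\sigma+\delta\ge0 .$$
By (5.2) and (2.7), $X(0)$ tends to the defect plus $\delta$, so $X(0)<2\eta_0$. Lemma 5.2 gives a Jordan domain $W$ on which $\sigma>5b/4$. On its boundary, $\sigma<7b/4$ and $X\le b/8$. Define on $\overline W$
$$\tilde\sigma=\sigma-2b-4\delta+\min(X,b)=\min\Big(-\tfrac1q\log|R|-2b-3\delta,\ \ \sigma-b-4\delta\Big),\tag{5.3}$$
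$$\tilde\psi=\psi-\min(X/b,1).$$

The function $\tilde\sigma+\log|\varepsilon|$ is continuous and superharmonic, and $\tilde\sigma<0$ on $\partial W$. Let $\tilde\Omega\Subset W$ be the component of $\{\tilde\sigma>0\}$ containing $0$. It is simply connected by the minimum principle, and assertion 1 holds.

Where $X\ge b$ we have $\tilde\sigma\ge b/4-4\delta>b/5$. Therefore
$$\tilde\sigma=-\tfrac1q\log|R|-2b-3\delta\quad\text{wherever }\tilde\sigma<b/5.\tag{5.4}$$
This proves (S1).

Where $\tilde\psi>0$ we have $\psi>0$ and $X<b$, so $X$ is harmonic there. Also $\tilde\psi(0)\ge1/2+b-2\eta_0/b\ge1/2+b/2$. This proves (S2).

By (5.1), (5.2) and (2.7), the new defect tends to $3\delta<\eta$.

By (5.4) and the argument principle, the new flux is $2\pi/q$ times the number of zeros of $R$ in $\tilde\Omega$. The function $R/\varepsilon^q$ is bounded by $e^{C'q}$ on $\Omega^*$, where $C'$ depends only on the given stage. Its modulus at $0$ is at least $4^{-q}$, by (2.1). Apply Jensen's inequality with the Green function of $\Omega^*$. It bounds the number of zeros of $R$ in the compact set $\Omega^*\cap\{\sigma\ge5b/4\}$ by $\tilde mq/2\pi$, with $\tilde m$ independent of $q$ and $\eta$.

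**5.3.3** *The new circles.* Let $\varepsilon\in\tilde\Omega$, $H=H_{\tilde\omega}$ and $s'=\tilde\sigma+2\delta$. From now on $\alpha$, $\nabla$ and $\Phi$ refer to $\tilde\omega$, and $A$ refers to $H$. By (5.3),
$$s-s'\ge b+\delta,\qquad|R|e^{qs'}\le e^{-q(2b+\delta)}.$$
Lemma 3.2 then gives
$$|\Phi(H)|_{s'}\le C\big(|R|e^{qs'}+e^{-bq}e^{-q(s-s')}+e^{-2q(s-s')}\big)\le C\gamma^2e^{-\delta q}.$$
By Proposition 3.1 there is a solution $\tilde h_\varepsilon=H\circ g$ on $S_{\tilde\sigma+\delta}$, and $\|\tilde h_\varepsilon'-h_\varepsilon'\|_{\tilde\sigma}\to0$. This proves (S3) and, with (5.1), assertion 2.

**5.3.4** *The obstruction to analyticity.* Let $\varepsilon\in\tilde\Omega$ be real, with $\tilde\sigma(\varepsilon)<b/6$. Then $s>1.24\,b$, and (5.4) gives
$$e^{-2.19\,bq}\le|R|\le e^{-(2b+3\delta)q}.\tag{5.5}$$
By Lemma 3.2, both $R_{\tilde\omega}-R$ and $|T_{\tilde\omega}|_{2/q}$ are $O(e^{-2.24\,bq})=o(|R|)$. Since $H'/\bar h'\to1$, we get
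$$\Phi(H)=R\sin q\theta+o(|R|)\quad\text{on }S_{2/q}.$$

Apply the estimates of Proposition 3.1 on this thin strip, with loss of width $1/q$. They concern the same lift $g$, and now $\kappa\le C|R|/\gamma^2\le Ce^{-3\delta q}$. On $\mathbb R$, the function $d=\nabla_+g-\alpha$ therefore satisfies $|d|\le Cq^2\gamma\kappa$ and $|d'|\le Cq^3\gamma\kappa$.

Put $\xi=d\circ g^{-1}$, so that
$$H^{-1}\circ\tilde\varphi_\varepsilon\circ H=\mathrm{id}+\alpha+\xi .$$
We have $d(\theta-\alpha)=\xi(g(\theta)-\alpha)+O(|d||d'|)$. As $\Phi(H\circ g)=0$, formula (3.3) gives on $\mathbb R$
$$\Phi(H)+\nabla(A\xi)=O(q^5\gamma^2\kappa^2)=o(|R|).$$
Take the $q$-th Fourier coefficient. Since $|1-e^{-iq\alpha}|\le e^{-bq}$, (5.5) yields
$$|\widehat{A\xi}(q)|\ge\tfrac13e^{-1.19\,bq}.\tag{5.6}$$

Set $\iota=e^{-q}$, and suppose that some $\varphi$ as in assertion 3 lies within $\iota$ of $\tilde\varphi_\varepsilon$. The lift $H$ is real, and $|H'-1|\le1/200$ on $S_{1.24b}$. So it is injective there, and its image contains $S_{1.23b}$. The map $\varphi\circ H$ sends $S_{1.2b}$ into $S_{1.22b}$.

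Hence $H^{-1}\circ\varphi\circ H-\mathrm{id}-\alpha$ is periodic, holomorphic and $O(1)$ on $S_{1.2b}$. On $\mathbb R$ it differs from $\xi$ by $O(e^{-q})$. It follows that $\widehat{A\xi}(q)=O(e^{-1.2\,bq})$, which contradicts (5.6) for large $q$. $\square$

### 5.4 Smooth non-analytic circles

**Theorem 5.4** *Let $x\in\mathbb R$ and $\eta>0$. There are a Brjuno number $\omega$ and a parameter $\varepsilon_*$, with*
$$|\omega-x|<\eta,\qquad B(\omega)>1/\eta,\qquad0<\varepsilon_*\le e^\eta K(\omega),$$
*such that the standard map with parameter $\varepsilon_*$ has an invariant circle of rotation number $\omega$ which is $C^\infty$ and not analytic. The dynamics on it is $C^\infty$ conjugate to the rotation. In particular $\varepsilon_c(\omega)\le e^\eta K(\omega)$.*

*Proof.* Let $b_k=20^{-k}b_0$, with $b_0=\min(1/2,\eta/10)$. Proposition 4.1 gives a stage of size $b_0$, flux $m_0=2\pi$ and defect less than $\eta_0(b_0,m_0)$. We may take its rotation number $\omega^{(0)}$ within $\eta/2$ of $x$, with $B(\omega^{(0)})>1/\eta$. Its domain is a disk of radius at most $K(\omega^{(0)})$.

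Apply Proposition 5.3 repeatedly. From stage $k$ we first obtain the bound $m_{k+1}$. We then choose a tolerance $\eta^{(k)}<\eta_0(b_{k+1},m_{k+1})$, and obtain stage $k+1$ together with a number $\iota_k$. Each tolerance may be as small as we like in terms of the previous choices. We require that $\eta^{(k)}\le e^{-k^2}$, and that $\sum_{j>k}\eta^{(j)}\le c\,\iota_k$ with $c$ small.

The rotation numbers converge to some $\omega$, as close to $\omega^{(0)}$ as we wish. Since $B$ is lower semicontinuous,
$$1/\eta<B(\omega)\le B(\omega^{(0)})+3b_0.$$
By Theorem 2.6, we can therefore ensure that $K(\omega^{(0)})\le e^\eta K(\omega)$.

Let $\varepsilon_k$ be the smallest positive real number outside $\Omega_k$. This sequence decreases strictly to a limit $\varepsilon_*\le K(\omega^{(0)})$, which belongs to every $\Omega_k$. For $j>k$ we have $\sigma_j(\varepsilon_j)=0$. Assertion 1 of Proposition 5.3 then gives $\sigma_{k+1}(\varepsilon_j)\le3\sum_{i>k}b_i$. Letting $j\to\infty$, and using that $\varepsilon_*\in\Omega_{k+2}$, we get
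$$b_{k+1}<\sigma_{k+1}(\varepsilon_*)\le3b_k/19<b_k/6.\tag{5.7}$$
In particular $\varepsilon_*\ne0$.

Fix the parameter $\varepsilon_*$. By (5.7) and Cauchy's estimates, the lifts of stages $k$ and $k+1$ differ by $O(e^{-k^2}b_{k+1}^{-n})$ in $C^n(\mathbb R)$, for each $n$. They converge to a $C^\infty$ solution $h$ of (1.1), with $|h'-1|\le1/400$.

Let $\varphi(x)=h(h^{-1}(x)+2\pi\omega)$. The invariant circle is the graph of $x-\varphi^{-1}(x)$. By our choice of tolerances, $\varphi$ is within $\iota_k$ of the circle map of stage $k+1$, for every $k$.

If the circle were analytic, $\varphi$ would be analytic. As $|\varphi'-1|<1/150$ on $\mathbb R$, we would have $|\varphi'-1|_{2b_k}\le1/100$ for large $k$. By (5.7), this contradicts assertion 3 of Proposition 5.3.

Finally, an area-preserving twist map has at most one homotopically non-trivial invariant circle with a given irrational rotation number [KH, Section 13.2]. Hence $\varepsilon_c(\omega)\le\varepsilon_*$. $\square$

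**Corollary 5.5** *On the Brjuno numbers of any open interval, $\log\varepsilon_c+\beta B$ is unbounded below if $\beta<2$, and unbounded above if $\beta\ge2$.*

*Proof.* The function $\Upsilon$ is bounded. Theorem 5.4 gives numbers in the interval with $B\to\infty$ and
$$\log\varepsilon_c+\beta B\le C-(2-\beta)B.$$
This settles the case $\beta<2$. If $\beta\ge2$, take $p/q$ in the interval. Then
$$\log\varepsilon_c(\omega_N)+\beta B(\omega_N)\ge\log\frac{\varepsilon_c(\omega_N)}{K(\omega_N)}-C,$$
which tends to $+\infty$ by Proposition 4.2. $\square$

*Remark 5.6* The lower bound $\varepsilon_c\ge\rho\ge ce^{-2B}$ given by [BG2] therefore has the best possible exponent. The numbers of Theorem 5.4 have infinitely many very large partial quotients. So there is no conflict with the exponent close to $1$ observed near a fixed rational number in [MS, CL, BG3].

## A1. Appendix: continued fractions

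We use the classical relations
$$\frac1{2q_{k+1}}<\beta_k=|q_k\omega-p_k|=\frac1{q_{k+1}+q_kx_{k+1}}<\frac1{q_{k+1}},\qquad\|j\omega\|_{\mathbb Z}\ge\beta_k\quad(0<j<q_{k+1}).\tag{A1.1}$$
A reduced fraction with $|\omega-p/q|<1/(2q^2)$ is a convergent of $\omega$. If all partial quotients are at most $N$, then (3.1) holds with $\gamma=1/(N+2)$. The two expansions of a rational number give the same value of $B_{finite}$.

**Lemma A1.1** *With the notation of Section 2.3,*
$$B_k(\omega)=B_{finite}(p/q)+O(1/Q),$$
$$B_{k+1}(\omega)=B_{finite}(p/q)+\frac1q\log\frac1{q^2|\tau|}+O\Big(\frac{\log2Q}Q\Big).$$

*Proof.* Between $p/q$ and $\omega$, the partial quotients of index at most $k$ are constant. For $j<k$, the derivatives of $\beta_{j-1}$ and $x_j$ have moduli $q_{j-1}$ and $\beta_{j-1}^{-2}$. So the $j$-th term of $B$ has derivative at most $q_{j-1}/x_j+1/\beta_j\le Cq_{j+1}$ in modulus. Summing over $j<k$ and multiplying by $|\tau|$ gives the first formula.

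The second follows from $\beta_{k-1}=q^{-1}(1+O(q/Q))$ and $x_k=q|\tau|/\beta_{k-1}$. $\square$

In particular, $B$ tends to $+\infty$ at rational points. Its terms are non-negative and continuous at irrational points. So $B$, extended by $+\infty$ on $\mathbb Q$, is lower semicontinuous.

**Lemma A1.2** *Let $\omega,\omega'$ be irrational, with $0<t=|\omega-\omega'|<10^{-4}$.*

1. *If $k\ge1$ and $2q_kq_{k+1}t<1$, then $p_{k-1}/q_{k-1}$ is a convergent of $\omega'$.*
2. *The two numbers have a common convergent which is followed, in both expansions, by a denominator at least $ct^{-1/2}$.*

*Proof.* Under the hypothesis of assertion 1, (A1.1) shows that no fraction of denominator at most $q_k$ separates $\omega$ from $\omega'$. The numbers sharing the partial quotients of $\omega$ up to index $k-1$ form an interval whose endpoints are such fractions. This proves assertion 1.

For assertion 2, choose $k$ with $q_k\le t^{-1/2}/10<q_{k+1}$. If $q_{k+1}\ge4q_k$, then $|\omega'-p_k/q_k|<1/(2q_k^2)$, and we take $p/q=p_k/q_k$. Otherwise assertion 1 applies, and we take $p/q=p_{k-1}/q_{k-1}$. In both cases $|q\omega-p|$ and $|q\omega'-p|$ are $O(\sqrt t)$, and (A1.1) concludes the proof. $\square$
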